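# Fractional joint moments of the Riemann zeta function and of Dirichlet L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hughes conjectured asymptotic formulas for $\int|Z|^{2k-r}|Z'|^r\,dt$, where $Z$ is Hardy's function. They have been proved only at isolated exponents. Assuming the Riemann hypothesis, we prove the conjecture for $k=1$ and every admissible real $r$, with error $O(T^{1/2+\varepsilon})$, for both $Z$ and $\zeta$. Assuming GRH, we prove the case $k=2$, $0\le r<5$, for the family of primitive Dirichlet $L$-functions. For this family we deduce the asymptotic formula for the fourth moment of $L'(\rho,\chi)$ predicted by Hughes, Keating and O'Connell. We also determine the order of magnitude of the joint moments of $\zeta$ for all $k>0$ and $r<2k+1$, unconditionally when $k\le2$.

## 1. Introduction

### 1.1 The problem and previous results

Let $Z(t)=e^{i\theta(t)}\zeta(\frac12+it)$. The joint moment conjecture of Hughes [Hu] states that, for $k>-\frac12$ and $-1<r<2k+1$,

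$$\int_T^{2T}|Z(t)|^{2k-r}|Z'(t)|^r\,dt\sim a(k)\,\mathcal V(k,r)\,T(\log T)^{k^2+r}.\tag{1}$$

Here $a(k)$ is the usual Euler product, with $a(1)=1$, and $\mathcal V(k,r)$ is the corresponding constant for random unitary matrices. There is a parallel conjecture with $\zeta$ in place of $Z$.

Dehaye [D] computed $\mathcal V(k,r)$ for even integers $r$ and singled out continuation in $r$ as the main open problem. The random matrix side has since advanced considerably. Winn [W] treated odd $r$ for integer $k$. Assiotis, Keating and Warren [AKW] proved that $\mathcal V(k,r)=\mathcal V(k,0)\,2^{-r}\,\mathbb E|X(k)|^r$ for $0\le r<2k+1$, for certain random variables $X(k)$. Assiotis, Bedert, Gunes and Soor [ABGS] found that $X(1)$ and $X(2)$ have densities

$$f_1(u)=\frac{\Re\, e^{2/(1+iu)}-1}{2\pi},\qquad f_2(u)=\frac1\pi\Re\,\frac{{}_2F_2\!\left(\frac52,1;4,5;\frac8{1-iu}\right)}{1-iu},$$

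with moments

$$\int|u|^rf_1(u)\,du=\frac{{}_1F_1(-r;2;2)}{\cos(\pi r/2)},\qquad \int|u|^rf_2(u)\,du=\frac{{}_2F_2(\frac52,-r;4,5;8)}{\cos(\pi r/2)}.\tag{2}$$

They stated the resulting explicit forms of (1) as conjectures. Throughout, removable singularities in $r$ are filled in by continuity.

Much less is known on the arithmetic side.

* For $k>0$, (1) is known for $k=1,2$ and even $r$, by work of Hardy–Littlewood, Ingham and Conrey [C]. Under RH it is known at one further point, $(k,r)=(1,1)$, where Conrey and Ghosh [CG] obtained the constant $(e^2-5)/4\pi$.
* Hughes, Lugmayer and Pearce-Crump [HLP] refined the Conrey–Ghosh theorem to an error $O(T/\log^NT)$ and predicted a formula with error $O(T^{1/2+\varepsilon})$. They note that the asymptotic for $\int|\zeta\zeta'|$ is unknown.
* For $k=0$, the Cauchy law for $Z'/Z$ is known under RH, and under weaker hypotheses [AW, So, NN].
* Curran and Heycock [CH] proved upper bounds of the conjectured order for $0\le r\le2k$, assuming RH when $k>2$.
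* The endpoint $r=2k+1$ corresponds to the discrete moments $\sum|\zeta'(\rho)|^{2k}$, conjectured by Hughes, Keating and O'Connell [HKO]. Under RH, Gonek [G] proved the case $k=1$, and Ng [Ng] found the order of magnitude for $k=2$. I know of no asymptotic for $k=2$, either for $\zeta$ or on average over Dirichlet $L$-functions.

### 1.2 Results

Put $x(t)=Z'(t)/(\theta'(t)Z(t))$ and $\ell_t=\log(t/2\pi)$. For large $\ell$ and a function $F(v)$ holomorphic on $|v-1|\le\frac12$, define

$$M_\ell[F]=\frac1{2\pi i}\oint_{|s-1|=1/4}\zeta(s)^2\,F\Big(1+\frac2\ell\frac{\zeta'}{\zeta}(s)\Big)e^{\ell(s-1)}\,ds,\qquad g_\ell(u)=\frac1\pi\Re\, M_\ell\Big[\frac1{v+iu}\Big].$$

**Theorem 1.** *Assume RH. Let $\varepsilon>0$, let $T$ be large, and let $T\le T'\le2T$.*

*(a) For every Borel function $\phi$ with $\|\phi\|:=\int_{\mathbb R}|\phi(u)|(1+u^2)^{-2}du<\infty$,*

$$\int_T^{T'}Z(t)^2\phi(x(t))\,dt=\int_T^{T'}\!\!\int_{\mathbb R}\phi(u)g_{\ell_t}(u)\,du\,dt+O_\varepsilon\big(\|\phi\|\,T^{1/2+\varepsilon}\big).$$

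*Moreover $g_\ell(u)=\ell f_1(u)+O((1+u^2)^{-2})$, uniformly in $u$.*

*(b) For $-1<r<3$,*

$$\int_T^{T'}|Z|^{2-r}|Z'|^r\,dt=\int_T^{T'}\Big(\frac{\ell_t}2\Big)^r\frac{M_{\ell_t}[v^r]}{\cos(\pi r/2)}\,dt+O_{r,\varepsilon}(T^{1/2+\varepsilon}).$$

*In particular, (1) holds for $k=1$ and all $-1<r<3$:*

$$\int_T^{2T}|Z|^{2-r}|Z'|^r\,dt\sim\frac{{}_1F_1(-r;2;2)}{2^r\cos(\pi r/2)}\,T(\log T)^{1+r}.$$

*(c) For $r<3$ we have $\int_T^{2T}|\zeta(\frac12+it)|^{2-r}|\zeta'(\frac12+it)|^r\,dt\sim C(r)\,T(\log T)^{1+r}$, where*

$$C(r)=\frac{\Gamma(1-r)}{\Gamma(1-r/2)^2}\sum_{j\ge0}\frac{(-r)_j}{(j+1)!\,(1-r/2)_j}.$$

Part (a) supplies the lower-order terms and the power saving in (c) as well. The constant for $\int|\zeta\zeta'|$ is

$$C(1)=\frac1\pi\Big(2-\sum_{j\ge2}\frac1{(j^3-j)(\frac12)_j}\Big)=0.5579\ldots$$

Part (b) with $r=1$ gives the power saving predicted in [HLP].

For the next theorem, fix nonnegative functions $\Psi\in C_c^\infty(0,\infty)$ and $W\in C_c^\infty(\mathbb R)$, with $\Psi\not\equiv0$ and $W>0$ on $[0,2]$. Write

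$$\langle F\rangle=\sum_q\frac{\Psi(q/Q)}{\varphi(q)}\sum_{\chi\bmod q}^{*}\int_{\mathbb R}W(t)F(t,\chi)\,dt,$$

where the star restricts to primitive characters. Let $Z_\chi(t)=e^{i\theta_\chi(t)}L(\frac12+it,\chi)$ be the real Hardy function of $\chi$. Put $\mathcal M=\langle Z_\chi^4\rangle$. This is the ordinary fourth moment. Its asymptotic is known [BH], and $\mathcal M\asymp Q\log^4Q$.

**Theorem 2.** *Assume GRH for Dirichlet $L$-functions. Put $\ell=\log Q$ and let $Q\to\infty$.*

*(a) Under the probability measure $F\mapsto\langle Z_\chi^4F\rangle/\mathcal M$, the variable $X=2Z_\chi'/(\ell Z_\chi)$ converges in law to $X(2)$.*

*(b) For $0\le r<5$, with $L$ and $L'$ evaluated at $\frac12+it$,*

$$\langle|Z_\chi|^{4-r}|Z_\chi'|^r\rangle\sim\frac{{}_2F_2(\frac52,-r;4,5;8)}{\cos(\pi r/2)}\Big(\frac\ell2\Big)^r\mathcal M,$$

$$\langle|L|^{4-r}|L'|^r\rangle\sim\Big(\frac\ell2\Big)^r\mathcal M\int_{\mathbb R}(1+u^2)^{r/2}f_2(u)\,du.$$

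*(c) With $\frac12+i\gamma$ running over the nontrivial zeros of $L(s,\chi)$,*

$$\sum_q\frac{\Psi(q/Q)}{\varphi(q)}\sum_{\chi\bmod q}^{*}\sum_\gamma W(\gamma)\,|L'(\tfrac12+i\gamma,\chi)|^4\sim\frac{\ell^5}{1440\pi}\,\mathcal M.$$

The constant in (c) is the one predicted by [HKO]. The zeros have density $\ell/2\pi$, and the random matrix constants for the discrete and continuous fourth moments are $1/8640$ and $1/12$. No hypothesis on automorphic forms is assumed.

**Theorem 3.** *Let $k>0$ and $r<2k+1$. If $k>2$, assume RH. Then*

$$\int_T^{2T}|\zeta(\tfrac12+it)|^{2k-r}|\zeta'(\tfrac12+it)|^r\,dt\asymp T(\log T)^{k^2+r}.$$

The new part of Theorem 3 is the upper bound for $r>2k$, where the power of $\zeta$ is negative. We do not obtain new asymptotics for $\zeta$ itself at $k=2$, or any asymptotics for non-integer $k$.

### 1.3 The method

Under RH, $x(t)$ is, up to a factor $i$, the boundary value of a function with positive real part to the right of the critical line. Its distribution is therefore determined by *holomorphic* test functions. For integer $k$ the weight $Z^{2k}$ is also holomorphic, so the whole problem can be moved into the half-plane of absolute convergence.

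The first observation underlies the unweighted Cauchy laws of Boole and of Aizenman–Warzel [AW]. Summing over a level set of $x(t)$ by residues extends the treatment of the zeros of $Z'$ in [CG].

For $k=2$, the square of the root number produces Kloosterman sums. We reduce to Kuznetsov's formula at a fixed level. The cusp forms then contribute less than the main term by a power of $\log Q$, and the Eisenstein series produce the random matrix answer.

We write $s=\sigma+it$.

## 2. A generating Dirichlet series

Take $k=1$ in Section 3 and $k=2$ in Section 4. For complex $|z|\le1$ put

$$\mathcal D_z(s,\chi)=L(s,\chi)^{2k}\exp\Big(z\frac{L'}L(s,\chi)\Big)=\sum_{n\ge1}\frac{a_z(n)\chi(n)}{n^s}.$$

We omit $\chi$ when $L=\zeta$. The Euler factor at $p$ is

$$\mathcal D_{z,p}=(1-y)^{-2k}\exp\Big(-\frac{zy\log p}{1-y}\Big),\qquad y=\chi(p)p^{-s}.$$

On the circle $|y|=p^{-\varepsilon}$ this expression is $O_\varepsilon(1)$. Cauchy's estimate and multiplicativity give the first of the following facts, uniformly in $z$. The other two are immediate.

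$$a_z(n)\ll_\varepsilon n^\varepsilon,\qquad a_z(p)=2k-z\log p,\qquad a_z(n)\ge0\ \text{ if }z\le0.\tag{3}$$

Let $\psi$ be a fixed primitive character whose $L$-function satisfies RH. Littlewood's estimates (see [T, §14.2] for $\zeta$) show that $\log L(s,\psi)$ and $(L'/L)(s,\psi)$ are $o(\log|t|)$ for $\sigma\ge\frac12+\varepsilon$. Hence

$$\mathcal D_z(s,\psi)\ll(1+|t|)^\varepsilon\qquad(\sigma\ge\tfrac12+\varepsilon,\ |s-1|\ge\varepsilon).\tag{4}$$

The only singularity in $\sigma>\frac12$ is an isolated one at $s=1$, when $\psi$ is trivial. Perron's formula therefore gives, uniformly in $|z|\le1$,

$$\sum_{n\le Y}a_z(n)=\frac1{2\pi i}\oint_{|s-1|=1/4}\mathcal D_z(s)\frac{Y^s}s\,ds+O(Y^{1/2+\varepsilon}).\tag{5}$$

## 3. Proof of Theorem 1

Write $\zeta(s)=\Delta(s)\zeta(1-s)$, and put

$$\omega(s)=-\frac12\frac{\Delta'}\Delta(s),\qquad V(s)=1+\frac{\zeta'(s)}{\omega(s)\zeta(s)}.$$

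Then $\omega(\frac12+it)=\theta'(t)$, and $\omega(s)=\ell_t/2+O(1/t)$ in vertical strips. The definition of $Z$ and the functional equation give

$$V(\tfrac12+it)=-ix(t),\qquad V(1-\bar s)=-\overline{V(s)}.\tag{6}$$

### 3.1 Three lemmas

**Lemma 1.** *Under RH, $\Re V(s)>0$ for $\frac12<\sigma\le4$ and all sufficiently large $t$.*

*Proof.* Put $\Sigma=\sum_\rho|s-\rho|^{-2}$. There is a zero within distance $O(1)$ of $s$, so $\Sigma\gg1$. Under RH, the Hadamard product gives $\Re(\xi'/\xi)(s)=(\sigma-\frac12)\Sigma$. Also $\omega V=\xi'/\xi-E$, where

$$E(s)=\frac1s+\frac1{s-1}+\frac14\frac{\Gamma'}\Gamma\Big(\frac s2\Big)-\frac14\frac{\Gamma'}\Gamma\Big(\frac{1-s}2\Big).$$

On the critical line $E$ is purely imaginary and $\omega$ is real. By Stirling's formula $E',\omega'\ll1/t$. Hence $\Re E$ and $\Im\omega$ are $O((\sigma-\frac12)/t)$.

The partial fraction formula for $\zeta'/\zeta$ gives

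$$\omega V\ll\log t+\sum_{|\gamma-t|\le1}|s-\rho|^{-1}\ll\log t+\Sigma.$$

Since $\Re\omega\sim\frac12\log t$, we conclude that

$$|\omega|^2\Re V=\Re(\omega V)\Re\omega+\Im(\omega V)\Im\omega\ge(\sigma-\tfrac12)\Big(\tfrac13\Sigma\log t-O\Big(\frac{\log t+\Sigma}t\Big)\Big)>0.\qquad\square$$

**Lemma 2.** *Let $\Phi$ be holomorphic with positive real part in the half-disc $\sigma>\frac12$, $|s-\frac12-iY|<3$. Then*

$$\int_{Y-1}^{Y+1}\int_{1/2}^2|\Phi(\sigma+it)|\,d\sigma\,dt\ll|\Phi(2+iY)|.$$

*Proof.* The Herglotz kernel $(e^{i\alpha}+w)/(e^{i\alpha}-w)$ is area-integrable on the unit disc. By the Herglotz representation, a function with positive real part on the disc therefore has area $L^1$-norm bounded by a constant times its modulus at $0$.

Map the half-disc conformally onto the disc, sending $2+iY$ to $0$. By Schwarz reflection, the derivative of this map is bounded away from zero on the closed rectangle of integration. Changing variables proves the lemma. $\square$

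**Lemma 3.** *Assume RH. Let $F$ be holomorphic with $|F|\le1$ on $|v-1|\le\frac12$. For $T/2\le T_1\le T_2\le3T$ and $s=1+\varepsilon+it$,*

$$\int_{T_1}^{T_2}\Delta(1-s)\zeta(s)^2F(V(s))\,dt=\int_{T_1}^{T_2}M_{\ell_t}[F]\,dt+O_\varepsilon(T^{1/2+\varepsilon}).$$

*Proof.* Gonek's stationary phase lemma [G, Lemma 5] states that, if $b_n\ll_\delta n^\delta$ for every $\delta>0$, then on this line

$$\int_1^Y\Delta(1-s)\sum_nb_nn^{-s}\,dt=2\pi\sum_{n\le Y/2\pi}b_n+O(Y^{1/2+\varepsilon}).$$

Apply it with $b_n=a_z(n)$ and use (5). Then extract the coefficient of $z^j$ by Cauchy's formula on $|z|=1$. Writing $A_j=\zeta^2(\zeta'/\zeta)^j$, we obtain, uniformly in $j\ge0$,

$$\int_{T_1}^{T_2}\Delta(1-s)A_j(s)\,dt=\int_{T_1}^{T_2}\frac1{2\pi i}\oint_{|w-1|=1/4}A_j(w)e^{\ell_t(w-1)}\,dw\,dt+O(j!\,T^{1/2+\varepsilon}).\tag{7}$$

On our line, $\zeta'/\zeta\ll_\varepsilon1$ and $\Delta(1-s)\ll T^{1/2+\varepsilon}$. Replacing $V(s)$ by $1+(2/\ell_t)(\zeta'/\zeta)(s)$ changes it by $O(1/T)$, which costs $O(T^{1/2+\varepsilon})$ in the integral.

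Expand $F(1+y)=\sum_j c_jy^j$, where $|c_j|\le2^j$. Put $J=\lfloor\frac1{10}\log T\rfloor$. On both sides of the claimed formula, the terms $j>J$ contribute $O(T^2(C_\varepsilon/\log T)^J)=O(1)$.

For $j\le J$, insert the monotone factor $(2/\ell_t)^j$ into (7) by partial integration. Since $4J/\ell_{T_1}\le\frac12$, the total error is

$$\ll T^{1/2+\varepsilon}\sum_{j\le J}(4/\ell_{T_1})^jj!\ll T^{1/2+\varepsilon}.\qquad\square$$

### 3.2 The kernel and the main term

For real $u$ define

$$K_u(v)=\frac1{v+iu}\quad(|u|\le1),\qquad K_u(v)=\frac{(iv/u)^3}{v+iu}\quad(|u|>1).$$

This function has residue $1$ at $v=-iu$ and satisfies $K_u(-\bar v)=-\overline{K_u(v)}$. On $|v-1|\le\frac12$ it is $O((1+u^2)^{-2})$. For $|u|>1$,

$$\frac1{v+iu}-K_u(v)=\frac1{iu}+\frac v{u^2}+\frac{iv^2}{u^3}.$$

The numbers $M_\ell[1]$ and $M_\ell[v^2]$ are real. Also $M_\ell[v]=0$, because its integrand is the derivative of $\ell^{-1}\zeta(s)^2e^{\ell(s-1)}$. Hence, for all $u$,

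$$g_\ell(u)=\pi^{-1}\Re M_\ell[K_u].\tag{8}$$

Shrink the contour in $M_\ell$ to $s=1+w/\ell$ with $|w|=16$. The argument of $F$ stays in $|v-1|\le\frac14$ during this deformation. We get

$$M_\ell[F]=\ell M_\infty[F]+O(\sup|F|),\qquad M_\infty[F]:=\frac1{2\pi i}\oint_{|w|=16}F\Big(1-\frac2w\Big)\frac{e^w}{w^2}\,dw.$$

Again $M_\infty[v]=0$. Computing two residues gives $M_\infty[1/(v+iu)]=\frac12(e^{2/(1+iu)}-1)$. Taking $F=K_u$ therefore yields

$$g_\ell(u)=\ell f_1(u)+O((1+u^2)^{-2}),\qquad f_1(u)\ll(1+u^2)^{-2}.\tag{9}$$

### 3.3 Summing over a level set

Consider

$$G(s)=\Delta(1-s)\zeta(s)^2K_u(V(s))=\zeta(s)\zeta(1-s)K_u(V(s))$$

for $-\varepsilon\le\sigma\le1+\varepsilon$ and large $t$. By (6), $G(1-\bar s)=-\overline{G(s)}$.

The function $V$ has simple poles at the zeros of $\zeta$, and $K_u(v)=O_u(|v|^2)$ at infinity. So $G$ is regular at those zeros. By Lemma 1 and symmetry, its only poles are the points $\frac12+it$ with $x(t)=u$.

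The function $1/(V+iu)$ has positive real part to the right of the critical line. Its poles on the line are therefore simple with positive residue. By (6) that residue is $-1/x'(t)$. Thus $x'(t)<0$ wherever $Z(t)\neq0$, and $G$ has residue $Z(t)^2/|x'(t)|$.

To bound horizontal integrals, put $\Phi=1/(V+iu)$ if $|u|\le1$, and $\Phi=(1/V-i/u)^{-1}$ if $|u|>1$. In the second case $K_u(V)=-u^{-4}V^2\Phi$. In both cases $\Re\Phi>0$ to the right of the line, and $\Phi(2+it)\ll1$ uniformly in $u$.

The Lindelöf bounds for $\zeta$ and for $\zeta V=\zeta+\zeta'/\omega$ give

$$G(s)\ll(1+u^2)^{-2}T^{1/2+2\varepsilon}|\Phi(s)|\qquad(\tfrac12<\sigma\le1+\varepsilon,\ t\asymp T).$$

By Lemma 2 and symmetry, every interval of length $2$ at height $\asymp T$ contains a height, depending on $u$, at which

$$\int_{-\varepsilon}^{1+\varepsilon}|G|\,d\sigma\ll(1+u^2)^{-2}T^{1/2+2\varepsilon}.$$

Let $T_1<T_2$ be two such heights. Apply the residue theorem to the rectangle between them. The two vertical sides together contribute $\pi^{-1}\Re\int_{T_1}^{T_2}G(1+\varepsilon+it)\,dt$. By Lemma 3 and (8),

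$$\sum_{\substack{T_1\le t\le T_2\\x(t)=u}}\frac{Z(t)^2}{|x'(t)|}=\int_{T_1}^{T_2}g_{\ell_t}(u)\,dt+O\Big(\frac{T^{1/2+2\varepsilon}}{(1+u^2)^2}\Big).\tag{10}$$

The summands are positive. By (9), moving an endpoint by $O(1)$ changes the main term by $O((1+u^2)^{-2}\log T)$. Approximating $[T,T']$ from inside and outside shows that (10) also holds for $T_1=T$ and $T_2=T'$, uniformly in $u\in\mathbb R$.

Multiply (10) by $\phi(u)$ and integrate over $u$. On the left, substitute $u=x(t)$ between consecutive zeros of $Z$. After renaming $\varepsilon$, this proves (a).

### 3.4 The moments

On the critical line,

$$|Z|^{2-r}|Z'|^r=\theta'^{\,r}Z^2|x|^r,\qquad|\zeta|^{2-r}|\zeta'|^r=\theta'^{\,r}Z^2(1+x^2)^{r/2}.$$

The factor $\theta'^{\,r}=(\ell_t/2)^r(1+O(1/t))$ can be inserted into (a) by partial integration. It remains to evaluate the integrals over $u$.

By conjugation symmetry, $g_\ell(u)=\pi^{-1}M_\ell[v/(v^2+u^2)]$. For $|r|<1$ and $\Re v>0$,

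$$\frac1\pi\int_{\mathbb R}\frac{|u|^rv}{v^2+u^2}\,du=\frac{v^r}{\cos(\pi r/2)}.$$

Hence $\int|u|^rg_\ell(u)\,du=M_\ell[v^r]/\cos(\pi r/2)$. By (9), this identity continues analytically to $-1<\Re r<3$. Together with (9) and (2), this proves (b).

For (c), (9) gives the asymptotic with $C(r)=2^{-r}\int(1+u^2)^{r/2}f_1(u)\,du$. Put $u=\tan\alpha$. Then

$$f_1(u)=\frac1{2\pi}\sum_{n\ge1}\frac{(2\cos\alpha)^n\cos n\alpha}{n!}.$$

For $r<-1$, integrate termwise using the classical formula

$$\int_{-\pi/2}^{\pi/2}\cos^a\alpha\,\cos n\alpha\,d\alpha=\frac{\pi\,\Gamma(a+1)}{2^a\,\Gamma(1+\frac{a+n}2)\,\Gamma(1+\frac{a-n}2)}$$

with $a=n-r-2$. The result is

$$C(r)=\frac2{\Gamma(-r/2)}\sum_{n\ge1}\frac{\Gamma(n-r-1)}{n!\,\Gamma(n-r/2)}.$$

Setting $n=j+1$ gives the stated formula. Analytic continuation extends it to $r<3$. $\square$

## 4. Proof of Theorem 2

Now $k=2$ and $\ell=\log Q$. Fix $\tau\ge0$ and put $z=-2\tau/\ell$. Implied constants may depend on $\tau$.

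We use Montgomery's bound [M, Theorem 10.1]:

$$\sum_{\chi\bmod q}^*\int_{-Y}^Y|L(\sigma+it,\chi)|^4\,dt\ll\varphi(q)Y\log^4(qY)\qquad\Big(Y\ge2,\ |\sigma-\tfrac12|\le\frac1{\log qY}\Big).\tag{11}$$

Define

$$m(\tau)=\frac1{(2\pi i)^2}\oint_{|w_1|=1}\oint_{|w_2|=1}(w_1-w_2)^2\prod_{j=1}^2\frac{e^{w_j+2\tau/w_j}}{w_j^4}\,dw_1\,dw_2.$$

Then $m=2(I_2I_4-I_3^2)$, where $I_a=\sum_j(2\tau)^j/(j!\,(j+a-1)!)$. Vandermonde's identity gives

$$I_aI_b=\sum_{j\ge0}\binom{2j+a+b-2}j\frac{(2\tau)^j}{(j+a-1)!\,(j+b-1)!}.$$

Hence

$$m(\tau)=-2\sum_{j\ge0}\frac{(2j+4)!\,(2\tau)^j}{j!\,(j+2)!\,(j+3)!\,(j+4)!}=-\frac16\,{}_1F_2(\tfrac52;4,5;8\tau).\tag{12}$$

The main step is the following.

**Proposition 4.** *Under GRH, with $L$ and $L'$ evaluated at $\frac12+it$,*

$$\Big\langle|L|^4\exp\Big(z\frac{L'}L\Big)\Big\rangle=\frac{m(\tau)}{m(0)}\,\mathcal M+o(Q\ell^4).$$

We prove it in §§4.1–4.4.

### 4.1 Moving off the critical line

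Let $\chi$ be primitive with conductor $1<q\ll Q$. GRH and the Hadamard product give

$$\Re\frac{L'}L(s,\chi)\ge-\tfrac12\log q-O(\log(|t|+2))\qquad(\tfrac12\le\sigma\le2),$$

away from the zeros. Since $z\le0$, it follows that for large $Q$

$$\mathcal D_z(s,\chi)\ll(1+|t|)\,|L(s,\chi)|^4\qquad(\tfrac12\le\sigma\le2).\tag{13}$$

In particular, $\mathcal D_z(s,\chi)$ is holomorphic for $\sigma>\frac12$ and continuous up to the critical line.

Let $\mathcal G(\chi)$ be the Gauss sum. The functional equation gives

$$|L(\tfrac12+it,\chi)|^4=\mathfrak g_{\chi(-1)}(t)\,\mathcal G(\bar\chi)^2q^{-1+2it}L(\tfrac12+it,\chi)^4,$$

where $\mathfrak g_{\pm1}$ are two fixed smooth functions of modulus $1$. So the left side of Proposition 4 is $S_1(g_1,\tau)+S_{-1}(g_{-1},\tau)$. Here $g_{\pm1}\in C_c^\infty(\mathbb R)$ do not depend on $Q$ or $\tau$, and

$$S_\eta(g,\tau)=\sum_q\frac{\Psi(q/Q)}{\varphi(q)}\sum_{\chi\bmod q}^*\chi(\eta)\mathcal G(\bar\chi)^2\int_{\mathbb R}g(t)q^{-1+2it}\mathcal D_z(\tfrac12+it,\chi)\,dt.$$

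It suffices to prove, for $\eta=\pm1$ and every Schwartz function $g$, that

$$S_\eta(g,\tau)=\frac{m(\tau)}{m(0)}S_\eta(g,0)+o(Q\ell^4).\tag{14}$$

By (11) and (13), $S_\eta(g,\tau)\ll Q\ell^4\sup_t(1+|t|)^3|g(t)|$. We may therefore restrict to a dense subspace of the Schwartz space. We take

$$g(t)=\int_0^\infty U(y)y^{-1/2+it}\,dy,\qquad U\in C_c^\infty(0,\infty).$$

Move the integral to $\sigma=2$ and apply Mellin inversion. This gives

$$S_\eta(g,\tau)=2\pi\sum_q\frac{\Psi(q/Q)}{q^2}\sum_na_z(n)U\Big(\frac n{q^2}\Big)K(\eta n;q),\tag{15}$$

where

$$K(n;q)=\frac1{\varphi(q)}\sum_{\chi\bmod q}^*\mathcal G(\bar\chi)^2\chi(n).$$

### 4.2 Reduction to a fixed level

Let $S(a,b;q)$ be the Kloosterman sum. Both $K(n;q)$ and $S(1,n;q)$ satisfy the twisted multiplicativity

$$K(n;q_1q_2)=K(n\bar q_2^{\,2};q_1)\,K(n\bar q_1^{\,2};q_2)\qquad((q_1,q_2)=1).$$

For $(n,q)=1$, summing over *all* characters in the definition of $K$ gives $S(1,n;q)$. For $\nu\ge2$, imprimitive Gauss sums modulo $p^\nu$ vanish, and $S(1,n;p^\nu)=0$ if $p\mid n$. Modulo $p$, the principal Gauss sum is $-1$, and $S(1,0;p)=-1$. Thus, for every $n$,

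$$K(n;p^\nu)=S(1,n;p^\nu)\quad(\nu\ge2),\qquad K(n;p)=S(1,n;p)+\kappa_p(n),$$

where

$$\kappa_d(n)=\prod_{p\mid d,\ p\nmid n}\frac1{1-p}.$$

Fix $R\ge2$ and let $P=\prod_{p\le R}p$. Then

$$\sum_{\substack{dc=q,\ (d,c)=1\\d\mid P}}\kappa_d(n)S(1,n\bar d^{\,2};c)=\sum_{\substack{bc=q,\ (b,c)=1\\(b,P)=1}}\mu(b)\kappa_b(n)K(n\bar b^{\,2};c).\tag{16}$$

Indeed, both sides are the twisted multiplicative function whose local factors are $K$ at primes $p\le R$ and $S$ at primes $p>R$.

The term $b=1$ on the right is $K(n;q)$. All other terms have $b>R$. We bound their contribution when they are substituted for $K$ in (15).

For $c=1$, the bound $|\kappa_b(n)|\le(b,n)/\varphi(b)$ and (3) give a total of $O(Q^\varepsilon)$.

For $c>1$, expand $K$ into primitive characters $\chi$ modulo $c$. We have

$$\sum_n\frac{a_z(n)\kappa_b(n)\chi(n)}{n^s}=\mathcal D_z(s,\chi)\prod_{p\mid b}\Big(1-\frac p{p-1}\mathcal D_{z,p}^{-1}\Big).$$

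Since $|z|\log p\ll1$, each factor in the product is $O(p^{-1/2})$ for $\sigma\ge\frac12$. So the product is $O(1)$. Moving the Mellin integral back to the critical line and using (13),

$$\sum_na_z(n)\kappa_b(n)\chi(n)U\Big(\frac n{b^2c^2}\Big)\ll bc\int_{\mathbb R}|g(t)|(1+|t|)\,|L(\tfrac12+it,\chi)|^4\,dt.$$

By (11) and $|\mathcal G(\bar\chi)|^2=c$, these terms contribute

$$\ll\sum_{b>R}\ \sum_{c\ll Q/b}(bc)^{-2}\cdot c\cdot bc\cdot\ell^4\ll\frac{Q\ell^4}R.$$

We may thus replace $K$ in (15) by the left side of (16). This gives

$$S_\eta(g,\tau)=\frac{2\pi}Q\sum_{d\mid P}\sum_na_z(n)\kappa_d(n)\,\mathcal K_d\Big(n,\frac n{Q^2}\Big)+O\Big(\frac{Q\ell^4}R+Q^\varepsilon\Big),\tag{17}$$

with an implied constant independent of $R$. Here

$$\mathcal K_d(n,v)=\sum_{(c,d)=1}\frac{S(\bar d^{\,2},\eta n;c)}{cd}\,F\Big(\frac{4\pi\sqrt n}{cd},v\Big),$$

$$F(y,v)=U\Big(\frac{y^2}{16\pi^2}\Big)\,\Psi\Big(\frac{4\pi\sqrt v}y\Big)\,\frac y{4\pi\sqrt v}.$$

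The function $F$ lies in $C_c^\infty((0,\infty)^2)$ and does not depend on $Q$ or $\tau$.

We shall show that, for each fixed $d$,

$$\sum_na_z(n)\kappa_d(n)\,\mathcal K_d(n,n/Q^2)=C_d\,m(\tau)\,Q^2\ell^4+O_d(Q^2\ell^{7/2}),\tag{18}$$

where $C_d$ is independent of $\tau$ and $Q$. Then (14) follows by comparing (17) at $\tau$ and at $0$, letting $Q\to\infty$, and then letting $R\to\infty$. The value of $C_d$ is never needed.

### 4.3 The spectral expansion

Put $N=d^2$. Let $f$ run over the holomorphic and Maass newforms with trivial character and level dividing $N$. Write $\lambda_f(n)$ for the normalized Hecke eigenvalues and $\mathfrak C_f\ge2$ for the analytic conductor.

Let $\psi$ run over primitive characters with conductor dividing $d$, and put

$$\lambda_{\psi,t}(n)=\sum_{n_1n_2=n}\psi(n_1)\bar\psi(n_2)(n_2/n_1)^{it}.$$

All these coefficients are taken to be zero at non-integers.

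**Lemma 5.** *Assume GRH for Dirichlet $L$-functions. For $n\ge1$,*

$$\mathcal K_d(n,v)=\sum_{B\mid N}\Big(\sum_fh_{f,B}(v)\lambda_f(n/B)+\sum_\psi\int_{\mathbb R}h_{\psi,B}(t,v)\lambda_{\psi,t}(n/B)\,dt\Big).$$

*The functions $h$ depend only on $d,\eta,F$. They are supported in a fixed compact set of $v\in(0,\infty)$ and have the following properties.*

1. *For every $A$, $\sum_f\mathfrak C_f^A\sup|h_{f,B}|<\infty$.*
2. *The function $h_{\psi,B}$ is smooth in $v$ and holomorphic for $|\Im t|\le\frac1{20}$. In that strip each $v$-derivative is $O_A((1+|t|)^{-A})$.*
3. *If $\psi$ is trivial, then $h_{\psi,B}(0,v)=0$.*

*Proof.* This is a regrouping of Kuznetsov's formula. For $(c,N)=1$, the sum $S(\bar N,\eta n;c)$ is the Kloosterman sum of modulus $c\sqrt N=cd$ for the cusps $\infty,0$ of $\Gamma_0(N)$ [KY, §2].

Kuznetsov's formula [DI, Theorem 1] expresses $\mathcal K_d(n,v)$ as a sum over an orthonormal basis of cusp forms, plus an integral over the Eisenstein series attached to the cusps. Each term is the product of three factors: a conjugated Fourier coefficient at $1$, a Fourier coefficient at $\eta n$, and a Bessel transform.

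Up to bounded constant factors, the transforms are the integrals of $F(y,v)\,dy/y$ against

$$J_{\nu-1}(y)\ \ (\text{weight }\nu),\qquad\frac{J_{2it}(y)-J_{-2it}(y)}{\sinh\pi t},\qquad K_{2it}(y)\cosh\pi t.$$

Insert the power series of the Bessel functions and integrate by parts. Since $F$ is fixed, smooth and compactly supported, the transforms and their $v$-derivatives decay faster than any power of $\nu$ or $|t|$. They are holomorphic in $t$, with the same decay, in every horizontal strip.

Choose the cuspidal basis within the spaces spanned by the dilates of each newform $f$. The Fricke involution, which exchanges the cusps $\infty$ and $0$, preserves these spaces. So at either cusp the normalized coefficients have the form $\sum_{B\mid N}\alpha_B\lambda_f(n/B)$.

The $\alpha_B$ are determined by a unitriangular system from the coefficients at the divisors of $N$. By the spectral large sieve [DI, Theorem 2], they are polynomially bounded in $\mathfrak C_f$. Weyl's law now gives property 1.

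By [Y, Proposition 4.1 and Theorem 6.1], the normalized $n$th coefficient at $\infty$ of each Eisenstein series has the form

$$\sum_{\psi,B}\frac{\beta_{\psi,B}(t)}{L(1+2it,\psi^2\chi_0)}\,\lambda_{\psi,t}(n/B).$$

Here $\chi_0$ is the principal character modulo $N$, and each $\beta_{\psi,B}$ is a finite linear combination of functions $y^{it}$ with $y>0$. The same holds at the cusp $0$, because the Fricke involution permutes these Eisenstein series.

Under GRH, $1/L(1+2it,\psi^2\chi_0)$ is holomorphic and polynomially bounded for $|\Im t|\le\frac1{20}$. It vanishes at $t=0$ when $\psi$ is trivial. This gives properties 2 and 3. $\square$

### 4.4 Proof of (18)

**Cusp forms.** Only $n\asymp Q^2$ occurs. We have $|\kappa_d(n)|\le1$ and $a_z(n)\ge0$. Shrinking the circle in (5) to radius $1/\ell$ gives

$$\sum_{n\ll Q^2}a_z(n)\ll Q^2\ell^3.\tag{19}$$

Put $\sigma=1+1/\ell$. Rankin's trick and the Euler product give

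$$\sum_{n\ll Q^2}a_z(n)\lambda_f(n/B)^2\ll Q^2\exp\Big(\sum_{p\nmid N}\frac{(4+|z|\log p)\lambda_f(p)^2}{p^\sigma}\Big).$$

Here the primes dividing $N$ and the higher prime powers contribute a bounded factor. This follows from (3) and the Kim–Sarnak bound $|\lambda_f(p^\nu)|\le(\nu+1)p^{7\nu/64}$.

The Hadamard product of the Rankin–Selberg function $L(s,f\times f)$ gives the standard unconditional inequality (see [IK, Chapter 5])

$$\sum_{p\nmid N}\frac{\lambda_f(p)^2\log p}{p^y}\le\frac1{y-1}+O(\log\mathfrak C_f)\qquad(1<y\le2).$$

Use it at $y=\sigma$, and also integrate it over $\sigma\le y\le2$. The exponent above is then at most $4\log\ell+O(\log\mathfrak C_f)$. By Cauchy–Schwarz and (19),

$$\sum_{n\ll Q^2}a_z(n)|\lambda_f(n/B)|\ll\mathfrak C_f^{O(1)}Q^2\ell^{7/2}.$$

By property 1, the cusp forms contribute $O(Q^2\ell^{7/2})$ to (18).

**Eisenstein series.** Fix $\psi$ and $B$. Then

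$$\sum_n\frac{a_z(n)\kappa_d(n)\lambda_{\psi,t}(n/B)}{n^w}=\mathcal D_z(w+it,\psi)\,\mathcal D_z(w-it,\bar\psi)\,E(w,t,z),$$

where $E$ is holomorphic and bounded for $\Re w\ge\frac34$, $|\Im t|\le\frac1{20}$ and $|z|\le1$. Indeed, for $p\nmid d$ the coefficients of $p^{-w}$ agree on the two sides. So the Euler factor of $E$ at such a prime is $1+O(p^{-7/5+\varepsilon})$.

Apply Mellin inversion to $h_{\psi,B}(t,\cdot)$. Put $s_1=w+it$, $s_2=w-it$ and $\delta=\frac1{20}$. The contribution to (18) becomes

$$\frac1{(2\pi i)^2}\int_{(1+\delta/2)}\int_{(1+\delta/2)}\mathcal D_z(s_1,\psi)\,\mathcal D_z(s_2,\bar\psi)\,Q^{s_1+s_2}H(s_1,s_2,z)\,ds_1\,ds_2.$$

By property 2, $H$ is holomorphic for $|\Re s_j-1|\le\delta$ and $|z|\le1$, and decays rapidly in both imaginary directions. As a function of its three variables, it does not depend on $Q$ or $\tau$.

If $\psi$ is nontrivial, move both lines to $1-\delta$. By (4), the integral is $O(Q^{2-2\delta})$.

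If $\psi$ is trivial, we may replace $H$ by its symmetrization in $s_1,s_2$. By property 3, it vanishes when $s_1=s_2$. A symmetric holomorphic function that vanishes on the diagonal does so to second order. Hence $H=(s_1-s_2)^2H_1$ with $H_1$ holomorphic.

Move first $s_1$ and then $s_2$ to the line $1-\delta$. Up to an error $O(Q^{2-\delta/2})$, what remains is the integral over the circles $s_j=1+w_j/\ell$, $|w_j|=1$. On these circles

$$\mathcal D_z(s_j)=\ell^4w_j^{-4}e^{2\tau/w_j}\big(1+O(1/\ell)\big),\qquad H_1=H_1(1,1,0)+O(1/\ell).$$

The integral is therefore $H_1(1,1,0)\,m(\tau)\,Q^2\ell^4+O(Q^2\ell^3)$.

This proves (18), and hence Proposition 4. $\square$

### 4.5 The limit law

On the support of the weights, $\theta_\chi'(t)=\ell/2+O(1)$. Since $Z_\chi'/Z_\chi=i(\theta_\chi'+L'/L)$,

$$\exp(zL'/L)=e^{\tau}e^{i\tau X}\big(1+O(1/\ell)\big).$$

Proposition 4 and (12) give, for $\tau\ge0$,

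$$\frac{\langle Z_\chi^4e^{i\tau X}\rangle}{\mathcal M}\longrightarrow e^{-|\tau|}\,{}_1F_2(\tfrac52;4,5;8|\tau|).$$

Complex conjugation gives the same limit for $\tau<0$. Termwise Fourier inversion of the right side gives $f_2$. Lévy's continuity theorem proves (a).

### 4.6 Moments and the sum over zeros

Write $Z_j=(2/\ell)^jZ_\chi^{(j)}$, so that $X=Z_1/Z_0$. By (11) and Cauchy's formula, $\langle Z_j^4\rangle\ll Q\ell^4$ for $j\le2$. The same bound holds with $W$ replaced by $|W'|$.

Write $[y]^a=\operatorname{sgn}(y)|y|^a$, and let $0<\alpha\le\frac14$. The function $W[Z_0]^\alpha[Z_1]^{4-\alpha}$ is absolutely continuous with compact support. So its derivative has integral zero, which gives

$$\alpha\langle Z_0^4|X|^{5-\alpha}\rangle=-(4-\alpha)\big\langle\operatorname{sgn}(Z_0)|X|^{-\alpha}|Z_1|^3Z_2\big\rangle+O(Q\ell^3).\tag{20}$$

The error term comes from $W'$.

Since $|X|^{-\alpha}|Z_1|^3=|Z_0|^\alpha|Z_1|^{3-\alpha}$, Hölder's inequality bounds the right side by $O(Q\ell^4)$. As $\alpha$ may be arbitrarily small,

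$$\langle Z_0^4|X|^r\rangle\ll_r\mathcal M\qquad(0\le r<5).\tag{21}$$

Thus $|X|^r$ is uniformly integrable for each $0\le r<5$. Part (b) follows from (a), (2), and the identity $|L'/L|^2=\theta_\chi'^{\,2}+(Z_\chi'/Z_\chi)^2$.

Let $\mathcal N$ be the left side of (c). Repeat the integration by parts with $\alpha=0$. The function $W\operatorname{sgn}(Z_0)[Z_1]^4$ jumps by $2W(\gamma)Z_1(\gamma)^4$ at each zero $\gamma$. This is also true at a multiple zero, where the jump is $0$. Hence

$$2(2/\ell)^5\mathcal N=-4\big\langle\operatorname{sgn}(Z_0)|Z_1|^3Z_2\big\rangle+O(Q\ell^3).\tag{22}$$

We compare (20) and (22). We have $\big||X|^{-\alpha}-1\big|\ll\alpha(|X|^{1/2}+|X|^{-1/2})$. By Hölder's inequality and (21),

$$\big\langle|X|^{\pm1/2}|Z_1|^3|Z_2|\big\rangle\le\langle Z_0^4|X|^{4\pm2/3}\rangle^{3/4}\langle Z_2^4\rangle^{1/4}\ll\mathcal M.$$

So the right sides of (20) and (22) differ by $O(\alpha\mathcal M+Q\ell^3)$. Using (b), for fixed $\alpha$ we obtain

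$$2\Big(\frac2\ell\Big)^5\frac{\mathcal N}{\mathcal M}=\frac{\alpha\,{}_2F_2(\frac52,\alpha-5;4,5;8)}{\sin(\pi\alpha/2)}+O(\alpha)+o(1).$$

Let $Q\to\infty$ and then $\alpha\to0$. Since

$${}_2F_2(\tfrac52,-5;4,5;8)=1-5+\tfrac{28}3-8+\tfrac{22}7-\tfrac{143}{315}=\tfrac1{45},$$

the limit is $2/(45\pi)$. This proves (c). $\square$

## 5. Proof of Theorem 3

**Lemma 6.** *Let $k>0$ and $0<a<1$. If $f\not\equiv0$ is holomorphic on $|w|\le18$, then*

$$\int_{-1}^1|f'(y)|^{2k}\Big|\frac{f'(y)}{f(y)}\Big|^a\,dy\ll_{k,a}\max_{|w|\le18}|f(w)|^{2k}.$$

*Proof.* Normalize the maximum to be $1$. Choose $w_0$ with $|w_0|\le2$ and $|f(w_0)|=\max_{|w|\le2}|f|=:e^{-A}$. By Cauchy's estimate, $|f'|\le e^{-A}$ on $[-1,1]$.

Apply Jensen's formula and Landau's lemma [T, §3.9, Lemma $\alpha$] in the disc $|w-w_0|\le16$. For $y\in[-1,1]$ they give

$$\frac{f'}f(y)=\sum_{|\rho-w_0|\le8}\frac1{y-\rho}+O(1+A),$$

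where the sum runs over $O(1+A)$ zeros of $f$. Since $a<1$, it follows that $\int_{-1}^1|f'/f|^a\,dy\ll1+A$. Finally, $e^{-2kA}(1+A)\ll1$. $\square$

Put

$$I(r)=\int_T^{2T}|\zeta(\tfrac12+it)|^{2k}\,\Big|\frac{\zeta'(\frac12+it)}{\theta'(t)\,\zeta(\frac12+it)}\Big|^r\,dt.$$

We must show that $I(r)\asymp T(\log T)^{k^2}$.

This is known for $r=0$. The upper bound is due to Heap, Radziwiłł and Soundararajan [HRS] for $k\le2$, and to Harper [Ha] under RH. The lower bound holds unconditionally [HS].

Apply Lemma 6 to $f(w)=\zeta(\frac12+i(t_0+w/\log T))$. By subharmonicity, the maximum of $|f|^{2k}$ on $|w|\le18$ is bounded by a constant times its area integral over $|w|\le19$. Integrating over $t_0\in[T-1,2T+1]$ gives

$$I(2k+a)\ll\max_{|\sigma-1/2|\le19/\log T}\int_{T/2}^{3T}|\zeta(\sigma+it)|^{2k}\,dt.$$

By the functional equation, we may assume $\sigma\ge\frac12$. The function

$$\sigma\mapsto\int_{\mathbb R}\big|(1-1/s)\,\zeta(s)\,e^{s^2/T^2}\big|^{2k}\,dt$$

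is convex on $[\frac12,2]$, because its integrand is subharmonic and rapidly decreasing. It is $O(T(\log T)^{k^2})$ at $\sigma=\frac12$ and $O(T)$ at $\sigma=2$. Hence $I(2k+a)\ll T(\log T)^{k^2}$ for every $0<a<1$.

On the critical line $|\zeta'/\zeta|\ge\theta'$, so $I(r)$ increases with $r$. This gives the upper bound for all $r<2k+1$, and the lower bound for $r\ge0$.

For $r<0$, Hölder's inequality gives $I(0)\le I(r)^\beta I(\frac12)^{1-\beta}$ with $\beta=1/(1-2r)$. This yields the remaining lower bound. $\square$

## References

[ABGS] T. Assiotis, B. Bedert, M. A. Gunes, A. Soor, *On a distinguished family of random variables and Painlevé equations*, arXiv:2009.04760.

[AKW] T. Assiotis, J. P. Keating, J. Warren, *On the joint moments of the characteristic polynomials of random unitary matrices*, IMRN (2022).

[AW] M. Aizenman, S. Warzel, *On the ubiquity of the Cauchy distribution in spectral problems*, Probab. Theory Related Fields 163 (2015).

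[BH] H. M. Bui, D. R. Heath-Brown, *A note on the fourth moment of Dirichlet L-functions*, arXiv:0903.4008.

[C] J. B. Conrey, *The fourth moment of derivatives of the Riemann zeta-function*, Quart. J. Math. 39 (1988).

[CG] J. B. Conrey, A. Ghosh, *A mean value theorem for the Riemann zeta-function at its relative extrema on the critical line*, J. London Math. Soc. 32 (1985).

[CH] M. J. Curran, A. Heycock, *Sharp bounds for joint moments of the Riemann zeta function*, arXiv:2403.00902.

[D] P.-O. Dehaye, *Joint moments of derivatives of characteristic polynomials*, Algebra Number Theory 2 (2008).

[DI] J.-M. Deshouillers, H. Iwaniec, *Kloosterman sums and Fourier coefficients of cusp forms*, Invent. Math. 70 (1982).

[G] S. M. Gonek, *Mean values of the Riemann zeta-function and its derivatives*, Invent. Math. 75 (1984).

[Ha] A. J. Harper, *Sharp conditional bounds for moments of the Riemann zeta function*, arXiv:1305.4618.

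[HKO] C. P. Hughes, J. P. Keating, N. O'Connell, *Random matrix theory and the derivative of the Riemann zeta function*, Proc. R. Soc. A 456 (2000).

[HLP] C. Hughes, S. Lugmayer, A. Pearce-Crump, *The second moment of the Riemann zeta function at its local extrema*, arXiv:2411.05573.

[HRS] W. Heap, M. Radziwiłł, K. Soundararajan, *Sharp upper bounds for fractional moments of the Riemann zeta function*, arXiv:1901.08423.

[HS] W. Heap, K. Soundararajan, *Lower bounds for moments of zeta and L-functions revisited*, Mathematika 68 (2022).

[Hu] C. P. Hughes, *On the characteristic polynomial of a random unitary matrix and the Riemann zeta function*, PhD thesis, Bristol, 2001.

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[KY] E. M. Kıral, M. P. Young, *Kloosterman sums and Fourier coefficients of Eisenstein series*, arXiv:1710.00914.

[M] H. L. Montgomery, *Topics in Multiplicative Number Theory*, Lecture Notes in Math. 227, 1971.

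[Ng] N. Ng, *The fourth moment of $\zeta'(\rho)$*, Duke Math. J. 125 (2004).

[NN] J. Najnudel, A. Nikeghbali, *Cauchy laws for zeta logarithmic derivatives and stationary Stieltjes transforms*, arXiv:2609.15862.

[So] S. Sodin, *On the critical points of random matrix characteristic polynomials and of the Riemann $\xi$-function*, Quart. J. Math. 69 (2018).

[T] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.

[W] B. Winn, *Derivative moments for characteristic polynomials from the CUE*, Comm. Math. Phys. 315 (2012).

[Y] M. P. Young, *Explicit calculations with Eisenstein series*, arXiv:1710.03624.
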